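\documentclass[a4paper,10pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}

\newcommand\C{\mathbb C}
\newcommand\F{\mathbb F}
\newcommand\Pp{\mathbb P}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\Aa{\mathcal A}
\newcommand\Bb{\mathcal B}
\newcommand\Ee{\mathcal E}
\newcommand\Ii{\mathcal I}
\newcommand\Nn{\mathcal N}
\newcommand\Oo{\mathcal O}
\newcommand\Rr{\mathcal R}
\newcommand\tU{\widetilde U}
\newcommand\one{\mathbf 1}
\newcommand\pair[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}

\title{Modular Units for Cubic Threefolds and Plane Quintics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
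\maketitle

\begin{abstract}
We find three-term relations of Schottky type for the theta constants of cubic threefolds and of plane quintics, and show that the fundamental groups of the spaces of these hypersurfaces virtually surject onto a non-abelian free group. We also solve the weak Schottky problem for cubic threefolds by binomial equations.
\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

Let $U_{n,d}$ be the space of smooth complex hypersurfaces of degree~$d$ in~$\Pp^n$. It is the complement of an irreducible divisor in a projective space. Hence its units are constant, and its fundamental group has finite abelianization. Both properties may be lost on a finite \'etale cover.

By a \textsl{cross-ratio} on a smooth connected variety we mean a non-constant regular function~$\lambda$ such that $\lambda$ and ${1-\lambda}$ are both units. A group is \textsl{large} if some subgroup of finite index maps onto a non-abelian free group. A cross-ratio is a dominant morphism to ${\Pp^1\smallsetminus\{0,1,\infty\}}$, so on fundamental groups its image has finite index. Therefore a variety with a cross-ratio on some finite \'etale cover has a large fundamental group. The following cases are classical.

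\begin{theo}
\label{T.classic}
A finite \'etale cover of $U_{n,d}$ carries a cross-ratio in the case of
\begin{enumerate}
\item ${d\geqslant4}$ points on a line;
\item plane cubics {\rm(Legendre)};
\item cubic surfaces and plane quartics {\rm(Cayley and Coble; see~\cite{Na82,CGL09})}.
\end{enumerate}
\end{theo}

All of these come from configurations of points on a line or in a plane. In general, L\"onne~\cite{Lo09} has given a presentation of $\pi_1(U_{n,d})$. Carlson and Toledo~\cite{CT99} showed that, with few exceptions, the kernel of the monodromy representation has a Zariski-dense homomorphism to a non-compact semi-simple group. (They use the word ``large'' for this weaker property.) Salter~\cite{Sa24} extended their method to the topological monodromy of plane curves. These results leave open the following question:
\begin{quote}
\textsl{outside the list of Theorem~\ref{T.classic}, can $\pi_1(U_{n,d})$ be large, or at least have a subgroup of finite index with infinite abelianization?}
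\end{quote}
Its second half is the analogue for hypersurfaces of a well-known problem of Ivanov on mapping class groups~\cite{Iv06}. To our knowledge, no further example was known. We show that the answer is positive.

\begin{theo}
\label{T.large}
Let~$U$ be the space of smooth cubic threefolds or the space of smooth plane quintics. Then the level~$2$ cover~$\tU$ of~$U$ carries a cross-ratio which maps $\pi_1(\tU)$ onto the free group of rank~$2$. In particular, $\pi_1(U)$ is large; it has infinite virtual first Betti number, and does not have Kazhdan's property~{\rm(T)}.
\end{theo}

There are enough cross-ratios to detect every family. Here a \textsl{family} over~$B$ is a hypersurface in a projective bundle over~$B$, all of whose fibers are smooth hypersurfaces of the given degree.

\begin{theo}
\label{T.family}
Let~$B$ be a smooth connected variety with a non-isotrivial family of cubic threefolds or of plane quintics. Then some finite \'etale cover of~$B$ carries a cross-ratio, and $\pi_1(B)$ is large.
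\end{theo}

Our cross-ratios are roots of quotients of theta constants, like the modular units on modular curves~\cite{KL81}. Consider a principally polarized abelian variety~$A$ of dimension~$g$ with an odd theta characteristic, that is, a quadratic form~$q$ of Arf invariant~$1$ on ${H=H_1(A,\F_2)}$ whose polar form is the intersection pairing. The even characteristics are the forms ${q_v=q+\pair v\cdot}$, where~$v$ runs through
$$
\Rr=\{v\in H: q(v)=1\}.
$$
Let~$\theta_v$ be the theta constant with characteristic~$q_v$. A maximal subspace~$W$ on which~$q$ vanishes has dimension ${g-1}$, and its three non-zero cosets $W_1,W_2,W_3$ in~$W^\perp$ lie in~$\Rr$. Put
\begin{equation}
\label{E.R}
R_i=\prod_{v\in W_i}\theta_v,\qquad\qquad
\Psi_v=\theta_v^{-2^{g+2}}\prod_{w\in\Rr,\ \pair vw=0}\theta_w^8 .
\end{equation}
(The last product includes ${w=v}$.) For ${g\leqslant3}$ the three powers $R_i^{2^{3-g}}$, taken with suitable signs, have sum zero; these are relations of Jacobi and Riemann. For ${g=4}$ the same identity reads ${\sqrt{R_1}\pm\sqrt{R_2}\pm\sqrt{R_3}=0}$, and it is Schottky's equation for the Jacobians~\cite{Sc88}.

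The intermediate Jacobian of a cubic threefold~$X$ has dimension ${g=5}$, and its theta divisor has a single singular point, which is triple~\cite{Be82}. This point defines an odd characteristic~$q_X$. A plane quintic~$X$ has genus ${g=6}$, and an odd characteristic~$q_X$ given by $\Oo_X(1)$. In both cases we take ${A=J(X)}$ and ${q=q_X}$.

\begin{theo}
\label{T.theta}
Let~$X$ be a smooth cubic threefold or plane quintic, and put ${k=48}$ or ${k=96}$, respectively. Then no~$\theta_v$ vanishes, and the following holds.
\begin{enumerate}
\item For every~$W$ there is ${\lambda\in\C}$ with ${\lambda^k=(R_1/R_3)^8}$ and ${(1-\lambda)^k=(R_2/R_3)^8}$. Thus, after multiplying the terms by suitable roots of unity,
\begin{align*}
\sqrt[6]{R_1}+\sqrt[6]{R_2}+\sqrt[6]{R_3}&=0&&\text{for cubic threefolds},\\
\sqrt[12]{R_1}+\sqrt[12]{R_2}+\sqrt[12]{R_3}&=0&&\text{for plane quintics}.
\end{align*}
\item The monomial~$\Psi_v$ does not depend on ${v\in\Rr}$.
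\end{enumerate}
\end{theo}

Casalaina-Martin and Friedman~\cite{CF05,Ca08} characterized the intermediate Jacobians of cubic threefolds by the triple point, that is, by the vanishing of the gradient of an odd theta function; see also~\cite{GH12}. We show that, up to extra components, the binomial equations above suffice. Let~$\Aa_5^-$ be the moduli space of pairs $(A,q)$ with ${\dim A=5}$ and~$q$ odd.

\begin{theo}
\label{T.schottky}
Let ${\Bb\subset\Aa_5^-}$ be the locus where no~$\theta_v$ vanishes and all the~$\Psi_v$ are equal. Then the pairs $(J(X),q_X)$, with~$X$ a smooth cubic threefold, are dense in an irreducible component of~$\Bb$.
\end{theo}

We do not know whether~$\Bb$ has other components, nor whether the analogue of Theorem~\ref{T.schottky} holds for plane quintics. Our method rests on the numerical coincidence~\eqref{E.key} between the Pl\"ucker characters of the discriminant and the number~$2^g$, and we make no claim about other pairs $(n,d)$.

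\subsection{Notation and Conventions}

From now on $(n,d,g)$ is either $(4,3,5)$ or $(2,5,6)$, and ${k=3\cdot2^{g-1}}$. We write~$\Pp$ for the projective space of forms of degree~$d$ and ${\Delta\subset\Pp}$ for the discriminant, so that ${U=\Pp\smallsetminus\Delta}$.

We fix a quadratic space $(H,q)$ over~$\F_2$ of dimension~$2g$ and Arf invariant~$1$, with orthogonal group~$G$. For ${v\neq0}$ the transvection ${T_v(x)=x+\pair xv v}$ preserves a characteristic~$q'$ if and only if ${q'(v)=1}$.

The \textsl{level~$2$ cover}~$\tU$ consists of the pairs $(X,\varphi)$, where ${X\in U}$ and~$\varphi$ is an isometry from $(H,q)$ to $(H_{n-1}(X,\F_2),q_X)$. Beauville~\cite{Be86} proved that the monodromy group of~$U$ is the stabilizer in $\mathrm{Sp}_{2g}(\Z)$ of a quadratic form modulo~$2$. Such a stabilizer fixes only one characteristic, so this form is~$q_X$. Hence~$\tU$ is a connected Galois cover with group~$G$. By the Picard--Lefschetz formula,~$G$ is generated by the~$T_v$ with ${v\in\Rr}$.

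Let~$\Ee$ be the Hodge bundle of the family $J(X)$. The~$\theta_v^8$ are regular sections of $(\det\Ee)^{\otimes4}$ on~$\tU$ without common zeros, and~$G$ permutes them as it permutes~$\Rr$. For these and other standard facts on theta functions see~\cite{Ig72}. The sign~$\equiv$ denotes numerical equivalence.

\subsection{Plan of the Article}

Section~\ref{S.quadratic} contains the linear algebra of the set~$\Rr$. In Section~\ref{S.boundary} we restrict~$\tU$ to a general plane, compute the intersection numbers of the boundary curves, and construct the cross-ratios there. In Section~\ref{S.theta} we determine the divisors of the theta constants and prove Theorems~\ref{T.large},~\ref{T.family} and~\ref{T.theta}. Section~\ref{S.schottky} is devoted to Theorem~\ref{T.schottky}.

\section{The Quadratic Space}
\label{S.quadratic}

By Witt's theorem,~$G$ is transitive on~$\Rr$, and has three orbits on ${\Rr\times\Rr}$: the diagonal, the other orthogonal pairs, and the non-orthogonal pairs. On the space~$V$ of functions ${\Rr\to\Q}$ consider the symmetric, $G$-equivariant operator
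$$
(\Phi f)(v)=\sum_{w\in\Rr}(-1)^{\pair vw}f(w).
$$
We denote by~$\one_Y$ the characteristic function of a subset~$Y$, and by~$e_v$ that of~$\{v\}$.

\begin{lemm}
\label{L.Phi}
The set~$\Rr$ has ${N=2^{g-1}(2^g+1)}$ elements. Of these, $2^{2g-2}$ are orthogonal to a given ${v\in\Rr}$. We have ${V=V_+\oplus V_-}$, where~$\Phi$ acts on~$V_+$ as~$2^g$ and on~$V_-$ as~$-2^{g-1}$. The constants lie in~$V_-$, and ${\dim V_+=(2^g+1)(2^{g-1}+1)/3}$.
\end{lemm}

\begin{proof}
For ${u\in H}$ we have ${\sum_{w\in H}(-1)^{q(w)+\pair uw}=-2^g(-1)^{q(u)}}$, because~$q$ is odd. Hence
$$
\sum_{w\in\Rr}(-1)^{\pair uw}=
\begin{cases}
2^{2g-1}+2^{g-1},&u=0,\\
2^{g-1}(-1)^{q(u)},&u\neq0.
\end{cases}
$$
The case ${u=0}$ gives~$N$. The case ${u\in\Rr}$ gives ${\Phi\one_\Rr=-2^{g-1}\one_\Rr}$ and the number of elements orthogonal to~$u$. For ${v,v'\in\Rr}$ we have ${q(v+v')=\pair v{v'}}$, so the case ${u=v+v'}$ gives ${\Phi^2=2^{2g-1}+2^{g-1}\Phi}$. This yields the decomposition, and the dimension follows because the trace of~$\Phi$ is~$N$.
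\end{proof}

In particular, the functions in~$V_+$ have sum zero, and~$V_+$ is spanned by the functions ${(\Phi+2^{g-1})e_v}$. We need a second system of generators. Similar eigenvectors of finite Fourier transforms underlie the automorphic construction of Cayley's cross-ratios in~\cite{AF02}.

\begin{lemm}
\label{L.span}
The functions ${\one_{W_i}-\one_{W_j}}$, for all maximal subspaces~$W$ on which~$q$ vanishes, lie in~$V_+$ and span it.
\end{lemm}

\begin{proof}
The quotient $W^\perp/W$ is a plane on which~$q$ has no non-trivial zero. Thus ${\Rr\cap W^\perp=W_1\cup W_2\cup W_3}$, and two elements of this set are orthogonal exactly when they lie in the same coset. The function $\Phi\one_{W_1}$ vanishes outside~$W^\perp$, so
$$
\Phi\one_{W_1}=2^{g-1}(\one_{W_1}-\one_{W_2}-\one_{W_3}),
$$
and similarly for the other two cosets. This proves the first statement.

Fix ${v\in\Rr}$. The functions invariant under the stabilizer of~$v$ form a space of dimension~$3$. It contains the two independent elements~$\one_\Rr$ and ${(\Phi-2^g)e_v}$ of~$V_-$, so it meets~$V_+$ in the line spanned by ${(\Phi+2^{g-1})e_v}$. Choose~$W$ with ${v\in W_1}$ and average ${\one_{W_1}-\one_{W_2}}$ over the stabilizer. The result takes the value~$1$ at~$v$, and therefore spans that line.
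\end{proof}

\section{The Boundary Curves}
\label{S.boundary}

In this section we construct the cross-ratios over a general plane ${\Pi\subset\Pp}$. The curve ${C=\Pi\cap\Delta}$ is irreducible. Let~$S^\circ$ be the preimage of ${\Pi\smallsetminus C}$ in~$\tU$. By the Zariski--Lefschetz theorem,~$S^\circ$ is connected and ${\pi_1(S^\circ)\to\pi_1(\tU)}$ is an isomorphism. Let ${\pi\colon S\to\Pi}$ be the normalization of~$\Pi$ in~$S^\circ$, and let~$L$ be the preimage of a general line. The divisor~$L$ is ample, and ${L^2=|G|}$.

\subsection{Lemmas}

The first lemma is well known, except perhaps for the assertion on vanishing cycles modulo~$2$.

\begin{lemm}
\label{L.strata}
The curve~$C$ has only ordinary nodes and ordinary cusps. Its smooth points, nodes and cusps correspond, respectively, to hypersurfaces with one node, with two nodes, and with one $A_2$ singularity. In the second case the two vanishing cycles are non-zero and distinct modulo~$2$.
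\end{lemm}

\begin{proof}
Since ${d\geqslant3}$, the $3$-jet of a form at a point can be prescribed. Hence singularities other than~$A_1$ and~$A_2$ occur in codimension at least~$3$.

A form is singular at the $i$-th coordinate point~$p_i$ when the coefficients of the ${n+1}$ monomials $x_i^{d-1}x_j$ vanish, and these monomials are different for different~$i$. So three non-collinear singular points occur in codimension at least~$3$. Three collinear ones force a cubic to be singular along a line, which is already excluded, and force a quintic to contain a line, which happens in codimension~$4$.

The forms singular at~$p_0$ and~$p_1$ make up a linear space. Thus the locus of hypersurfaces with two singular points is irreducible, of codimension at least~$2$. This linear space contains the form
$$
x_0x_1x_2+x_0(x_3^2+x_4^2)+x_1x_3^2+x_4^3
\qquad\text{or}\qquad
x_0^3(x_1^2+x_2^2)+x_0^2x_1^3+x_1^2x_2^3,
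$$
which has a node at~$p_0$ and an $A_2$ point at~$p_1$. By symmetry, its general member has nodes at both points. So~$\Pi$ meets only the three strata named in the lemma, and meets them transversally. Along them the forms of degree~$d$ surject onto the sum of the Tjurina algebras, that is, they deform the singularities versally. This gives the local structure of~$C$.

By irreducibility, the last assertion can be tested on a two-nodal hypersurface close to the displayed one. Let~$v$ and~$w$ be the cycles vanishing at~$p_0$ and~$p_1$. The Milnor fiber of the $A_2$ point contains~$w$, and also a cycle~$w'$ with ${\pair w{w'}=1}$. It is disjoint from~$v$, so ${\pair v{w'}=0}$. Hence ${w\neq0}$ and ${w\neq v}$ modulo~$2$, and ${v\ne0}$ by symmetry.
\end{proof}

\begin{lemm}
\label{L.plucker}
The degree~$m$ of~$C$, the number~$\kappa$ of its cusps and the number~$\delta$ of its nodes are as in Table~\ref{Tab}.
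\end{lemm}

\begin{proof}
The normalization of~$C$ is the curve of pairs ${(x,f)\in\Pp^n\times\Pi}$ with~$f$ singular at~$x$. It is a smooth complete intersection of ${n+1}$ divisors of bidegree ${(d-1,1)}$. Its degrees with respect to~$\Pi$ and to~$\Pp^n$, and its genus~$\gamma$, are therefore given by
$$
m=(n+1)(d-1)^n,\qquad m'=\binom{n+1}2(d-1)^{n-1},\qquad 2\gamma-2=(n+1)(d-2)m'+(n-2)m.
$$
No member of~$\Pi$ is singular at a base point of~$\Pi$, and the tangent to~$C$ at $(x,f)$ is the line ${\{f'\in\Pi:f'(x)=0\}}$. So~$dm'$ tangents pass through a general point. The Hurwitz formula for the projection from this point, and the genus formula, give
$$
2\gamma-2=-2m+dm'+\kappa=m(m-3)-2\delta-2\kappa,
$$
which determines~$\kappa$ and~$\delta$.
\end{proof}

\begin{table}[hbt!]
\caption{The numerical invariants ($s$, $a$ and~$b$ are defined in~\eqref{E.sab})}
\label{Tab}
\begin{center}
\begin{tabular}{lcccccccccc}
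 & $g$ & $N$ & $m$ & $m'$ & $2\gamma-2$ & $\kappa$ & $\delta$ & $s$ & $a$ & $b$\\
\hline\\[-2.3ex]
cubic threefolds & 5 & 528 & 80 & 80 & 560 & 480 & 2320 & $-40$ & $232/51$ & $30/17$\\
plane quintics & 6 & 2080 & 48 & 12 & 108 & 144 & 882 & $-9$ & $147/341$ & $3/22$
\end{tabular}
\end{center}
\end{table}

\subsection{The Intersection Numbers}

By Lemma~\ref{L.strata} and the Picard--Lefschetz formula, the local monodromy group of~$\pi$ is
\begin{itemize}
\item ${\langle T_v\rangle\cong\Z/2\Z}$ at a smooth point of~$C$;
\item ${\langle T_v,T_w\rangle\cong(\Z/2\Z)^2}$ at a node, where ${v\neq w}$ and ${\pair vw=0}$;
\item ${\langle T_v,T_w\rangle\cong\mathfrak S_3}$ at a cusp, where ${\pair vw=1}$; its involutions are $T_v$, $T_w$ and $T_{v+w}$.
\end{itemize}
A finite normal cover is determined by its monodromy. So~$\pi$ is locally the quotient map of~$\C^2$ by a reflection group of type~$A_1$, ${A_1\times A_1}$ or~$A_2$, and~$S$ is smooth.

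For ${v\in\Rr}$ let~$D_v$ be the union of the components of $\pi^{-1}(C)$ with inertia group $\langle T_v\rangle$. It is a smooth curve, and
\begin{equation}
\label{E.total}
2\sum_{v\in\Rr}D_v=\pi^*C\equiv mL.
\end{equation}
Over a node there are $|G|/4$ points, and at each of them two curves $D_v,D_w$ with ${\pair vw=0}$ cross transversally. Over a cusp there are $|G|/6$ points, and at each of them three curves $D_v,D_w,D_{v+w}$ with ${\pair vw=1}$ cross pairwise transversally. There are no other intersections.

Hence the sum of ${D_v\cdot D_w}$ is $\delta|G|/2$ over the ordered orthogonal pairs with ${v\ne w}$, and $\kappa|G|$ over the ordered non-orthogonal pairs. Over all pairs it is $m^2|G|/4$, by~\eqref{E.total}. Since ${D_v\cdot D_w}$ is constant on the $G$-orbits, the number ${(N/|G|)\,D_v\cdot D_w}$ equals
\begin{equation}
\label{E.sab}
s=\frac{m^2}4-\frac\delta2-\kappa,\qquad
a=\frac{\delta/2}{2^{2g-2}-1},\qquad
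b=\frac{\kappa}{2^{2g-2}+2^{g-1}}
\end{equation}
on the diagonal, on the other orthogonal pairs and on the non-orthogonal pairs, respectively.

For ${f\in V}$ put ${D(f)=\sum_vf(v)D_v}$.

\begin{prop}
\label{P.num}
\begin{enumerate}
\item If ${f\in V_+}$ then ${D(f)\equiv0}$.
\item If~$E$ is an effective divisor and ${E\equiv cD_v}$, then ${E=cD_v}$.
\end{enumerate}
\end{prop}

\begin{proof}
Up to the factor $|G|/N$, the intersection matrix of the~$D_v$ is
$$
(s-a)I+\frac{a-b}2\,\Phi+\frac{a+b}2\,J,
$$
where all the entries of~$J$ are~$1$. On~$V_+$ it acts as the scalar
\begin{equation}
\label{E.key}
s+(2^{g-1}-1)\,a-2^{g-1}b=0.
\end{equation}
Indeed, in our two cases the left-hand side is
$$
-40+\frac{1160}{17}-\frac{480}{17}\qquad\text{and}\qquad-9+\frac{147}{11}-\frac{48}{11}.
$$
So $D(f)$ is orthogonal to every~$D_v$. Then ${D(f)^2=D(f)\cdot L=0}$, and the Hodge index theorem gives the first statement.

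Since~$C$ is irreducible,~$G$ is transitive on the components of $\pi^{-1}(C)$, and they all have the same self-intersection. It is negative, because the components~$C_i$ of~$D_v$ are disjoint and ${s<0}$. Write ${E=E'+\sum c_iC_i}$, where~$E'$ contains no~$C_i$. Then ${0\leqslant E'\cdot C_i=(c-c_i)C_i^2}$, so ${c_i\geqslant c}$. Thus ${E-cD_v}$ is effective and numerically trivial, hence zero.
\end{proof}

\subsection{The Pencils}

Fix~$W$ and put ${F_i=D(\one_{W_i})}$ for ${i=1,2,3}$. These three curves behave like the three classes of lines in a net. We show that they belong to a pencil, in the spirit of~\cite{FY07,To00}.

\begin{prop}
\label{P.pencil}
There is a rational function~$\lambda$ on~$S$ with
$$
\dv\lambda=F_1-F_3,\qquad \dv(1-\lambda)=F_2-F_3.
$$
It is a cross-ratio on~$S^\circ$, and it maps $\pi_1(S^\circ)$ onto ${\pi_1(\Pp^1\smallsetminus\{0,1,\infty\})}$.
\end{prop}

\begin{proof}
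Elements of two different cosets~$W_i$ are not orthogonal, and their sum lies in the third coset. Hence a point common to two of the~$F_i$ lies over a cusp, and all three curves pass through it, with smooth and pairwise transversal branches. Let~$\Sigma$ be the set of these points. It is not empty, since ${b>0}$.

By Lemma~\ref{L.span} and Proposition~\ref{P.num} we have ${F_1\equiv F_2\equiv F_3}$. These curves have no common components, so they are nef, and ${F_i^2=|\Sigma|>0}$. In particular, they are connected.

The line bundle ${\Nn=\Oo_S(F_1-F_3)}$ is numerically trivial. Its restriction to~$F_2$ is trivial, because both~$F_1$ and~$F_3$ cut out on~$F_2$ the reduced divisor~$\Sigma$. By Ramanujam's theorem~\cite{Ra72}, the inverse of a nef line bundle of positive self-intersection has no first cohomology, so ${H^1(S,\Nn(-F_2))=0}$. Therefore a trivializing section of $\Nn|_{F_2}$ extends to~$S$. Being numerically trivial with a non-zero section,~$\Nn$ is trivial.

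Choose~$\lambda$ with divisor ${F_1-F_3}$. Its restriction to~$F_2$ has neither zeros nor poles, so we may normalize it to be~$1$. Then ${\dv(1-\lambda)+F_3-F_2}$ is effective and numerically trivial, hence zero.

Near a point of~$\Sigma$, let~$y$ be an equation of~$F_3$ and put ${x=\lambda y}$. Then $x,y$ are local coordinates, and~$S^\circ$ is given by ${xy(x-y)\neq0}$. A loop $\sigma(t)$ in ${\C\smallsetminus\{0,1\}}$ is the image under ${\lambda=x/y}$ of the loop $(\varepsilon\sigma(t),\varepsilon)$, with~$\varepsilon$ small. This proves the surjectivity.
\end{proof}

\section{The Theta Constants}
\label{S.theta}

In this section we express the functions of Proposition~\ref{P.pencil} by theta constants, and so extend them to~$\tU$.

\subsection{The Divisors}

Let~$u$ be a local equation of~$C$ at a smooth point. The local monodromy is the transvection in the vanishing cycle, which is primitive: all vanishing cycles are conjugate, and two of those at a cusp have intersection number~$\pm1$. By the nilpotent orbit theorem~\cite{Sc73}, in a suitable symplectic basis the period matrix~$\tau$ has the following shape. The function ${\tau_{11}-(2\pi i)^{-1}\log u}$ and all the other entries are holomorphic at ${u=0}$, and the block $(\tau_{ij})_{i,j\geqslant2}$ stays in the Siegel space. The normalized differentials form a frame of the canonical extension of~$\Ee$, which we again denote by~$\Ee$.

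\begin{lemm}
\label{L.hodge}
The degree~$\ell$ of~$\Ee$ on a general line of~$\Pi$ satisfies ${\ell\leqslant m/8}$.
\end{lemm}

\begin{proof}
The line defines a Lefschetz pencil ${\mathcal X\to\Pp^1}$, where~$\mathcal X$ is the blow-up of~$\Pp^n$ along the base locus. Let~$\mathbb V$ be the local system of middle cohomology, and~$j$ the inclusion of the set of regular values. By Zucker's theorem~\cite{Zu79}, the group ${H^1(\Pp^1,j_*\mathbb V)}$ is a subquotient of the Hodge structure $H^n(\mathcal X)$, and its part of type ${(n/2+1,n/2-1)}$ is ${H^0(\Pp^1,\Ee\otimes\Omega^1_{\Pp^1})}$. The Riemann--Roch theorem then gives
$$
\ell-g\leqslant h^{n/2+1,\,n/2-1}(\mathcal X).
$$
For quintics~$\mathcal X$ is a rational surface, so ${\ell\leqslant6}$. For cubics the right-hand side is the geometric genus of the base locus. This is a $(3,3)$ complete intersection in~$\Pp^4$, with canonical bundle $\Oo(1)$ and geometric genus~$5$. So ${\ell\leqslant10}$.
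\end{proof}

\begin{prop}
\label{P.divisor}
The divisor of~$\theta_v^8$ on~$S$, computed with respect to $\pi^*(\det\Ee)^{\otimes4}$, is
$$
Z_v=2^{g-1}D_v+2\sum_{\pair vw=0}D_w .
$$
\end{prop}

\begin{proof}
We have extended~$\Ee$ outside a finite subset of~$\Pi$, which is enough to define the divisor. No~$\theta_v^8$ vanishes identically on~$S^\circ$, since otherwise all of them would, by the transitivity of~$G$.

Consider a general point of~$D_w$, and write~$q_v$ as $[\epsilon,\epsilon']$ in the basis chosen above. The monodromy ${\tau_{11}\mapsto\tau_{11}+1}$ replaces~$\epsilon'_1$ by ${\epsilon_1'+\epsilon_1+1}$. Hence ${\epsilon_1=1}$ if and only if~$T_w$ fixes~$q_v$. This means ${q_v(w)=1}$, that is, ${\pair vw=0}$. The term of index ${r\in\Z^g}$ in the theta series has order ${(r_1+\epsilon_1/2)^2/2}$ in~$u$. So~$\theta_v^8$ is always holomorphic, and it is divisible by~$u$ when ${\pair vw=0}$. As~$u$ vanishes doubly along~$D_w$, the divisor
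$$
E_v=Z_v-2\sum_{\pair vw=0}D_w
$$
is effective.

The~$Z_v$ are linearly equivalent to each other. Their sum is the pull-back of the divisor of $\prod\theta_v^8$ on~$\Pi$, which has degree $4N\ell$. Hence ${Z_v\equiv4\ell L}$. On the other hand, ${(\Phi+2^{g-1})e_v}$ lies in~$V_+$. By Proposition~\ref{P.num} and~\eqref{E.total},
\begin{equation}
\label{E.half}
2\sum_{\pair vw=0}D_w=D(\one_\Rr)+D(\Phi e_v)\equiv\frac m2L-2^{g-1}D_v .
\end{equation}
Therefore
$$
E_v+\Bigl(\frac m2-4\ell\Bigr)L\equiv2^{g-1}D_v .
$$
The left-hand side is effective by Lemma~\ref{L.hodge}. By the second part of Proposition~\ref{P.num}, the two sides are equal as divisors. So ${\ell=m/8}$ and ${E_v=2^{g-1}D_v}$.
\end{proof}

For an integer-valued ${f\in V}$ with sum zero, put ${\Theta(f)=\prod_v\theta_v^{8f(v)}}$.

\begin{coro}
\label{C.units}
The~$\theta_v$ do not vanish on~$\tU$, so that $\Theta(f)$ is a unit. Its divisor on~$S$ is ${D\bigl((\Phi+2^{g-1})f\bigr)}$. If ${f\in V_+}$, this divisor is $kD(f)$. If ${f\in V_-}$, then $\Theta(f)$ is constant on~$\tU$.
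\end{coro}

\begin{proof}
The zeros of $\prod\theta_v^8$ form a divisor on~$U$ which misses a general plane, so it is empty. The formula for the divisor follows from Proposition~\ref{P.divisor} and the equality in~\eqref{E.half}. If ${f\in V_-}$, then $\Theta(f)$ is constant over every general plane, and two general points of~$\tU$ lie over such a plane.
\end{proof}

\begin{rem}
Modulo constants, the units $\Theta(f)$ thus form a group of rank $\dim V_+$, which is $187$ for cubic threefolds and $715$ for plane quintics. The even theta constants satisfy $340$ and $1364$ independent homogeneous multiplicative relations, respectively.
\end{rem}

\subsection{Proof of Theorems~\ref{T.large} and~\ref{T.theta}}

Fix~$W$, and put ${u_1=(R_1/R_3)^8}$ and ${u_2=(R_2/R_3)^8}$. By Corollary~\ref{C.units} and Proposition~\ref{P.pencil}, the restrictions of~$u_1$ and~$u_2$ to~$S^\circ$ are constant multiples of~$\lambda^k$ and ${(1-\lambda)^k}$. Since ${\pi_1(S^\circ)\to\pi_1(\tU)}$ is onto, we have ${u_i=\mu_i^k}$ for some units~$\mu_i$ on~$\tU$.

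On~$S^\circ$ we have ${c_1\mu_1=\lambda}$ and ${c_2\mu_2=1-\lambda}$, with non-zero constants~$c_i$. The same holds over any other general plane, possibly with other constants. Hence the map ${(\mu_1,\mu_2)\colon\tU\to\C^2}$ sends three general points to collinear points, and its image lies in a line. This line contains the image of~$S^\circ$, so ${c_1\mu_1+c_2\mu_2=1}$ on the whole of~$\tU$. Thus ${\lambda=c_1\mu_1}$ is a cross-ratio on~$\tU$. It is surjective on fundamental groups by Proposition~\ref{P.pencil}, and Theorem~\ref{T.large} follows.

Next we determine the constants in the identities
$$
\lambda^k=c_1^ku_1,\qquad(1-\lambda)^k=c_2^ku_2 .
$$
For ${v\in W_3}$ the transvection~$T_v$ preserves~$W_3$ and exchanges~$W_1$ with~$W_2$. So it exchanges~$u_1$ with~$u_2$, and~$\lambda$ with ${1-\lambda}$. This gives ${c_1^k=c_2^k}$. For ${v\in W_2}$ it exchanges~$W_1$ with~$W_3$, so it takes~$\lambda$ to~$1/\lambda$ and~$u_2$ to $u_2/u_1$. Applying it to the second identity, and recalling that~$k$ is even, we get ${(1-\lambda)^k/\lambda^k=c_2^ku_2/u_1}$. Hence ${c_1^k=c_2^k=1}$, which proves the first part of Theorem~\ref{T.theta}.

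Finally, ${\Psi_v=\prod_w\theta_w^{8f_v(w)}}$, where
$$
f_v=\tfrac12\bigl(\one_\Rr+(\Phi-2^g)e_v\bigr)\in V_- .
$$
All the~$f_v$ have the same sum. By Corollary~\ref{C.units}, the sections~$\Psi_v$ span a vector space of dimension one, on which~$G$ acts by a character. This character is trivial, because~$T_v$ fixes~$\Psi_v$ and the~$T_v$ generate~$G$. Since~$G$ permutes the~$\Psi_v$ transitively, they are all equal. \qed

\medskip

In our two cases this strengthens the theorem of Carlson and Toledo.

\begin{coro}
The kernel of the monodromy representation ${\pi_1(U)\to\mathrm{Sp}_{2g}(\Z)}$ maps onto a non-abelian free group.
\end{coro}

\begin{proof}
The kernel lies in $\pi_1(\tU)$, and its image under~$\lambda$ is a normal subgroup of the free group of rank~$2$. Such a subgroup is either trivial or free non-abelian. If it were trivial, a subgroup of finite index in $\mathrm{Sp}_{2g}(\Z)$ would map onto~$\Z$, contradicting property~(T).
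\end{proof}

\subsection{Proof of Theorem~\ref{T.family}}

The group $\mathrm{PGL}_{n+1}(\C)$ acts on~$\tU$ and preserves the units $\Theta(f)$. Being connected, it also preserves their roots~$\lambda$. Let~$B'$ be a connected component of the finite \'etale cover of~$B$ which parametrizes the markings~$\varphi$ of the fibers. Local trivializations of the projective bundle give local morphisms from~$B'$ to~$\tU$. By the invariance, the pull-backs of each~$\lambda$ glue to a regular function on~$B'$, which omits~$0$ and~$1$.

Assume that these functions are constant, for all~$W$ and all orderings of the three cosets. By Lemma~\ref{L.span} and Corollary~\ref{C.units}, every $\Theta(f)$ has a power which is a constant times a monomial in the cross-ratios. So all the quotients $\theta_v^8/\theta_w^8$ are constant on~$B'$. The theta constants embed the moduli space of level $(4,8)$ in a projective space~\cite{Ig72}, so these quotients determine $J(X)$ up to finitely many possibilities. Hence $J(X)$ is constant. By the Torelli theorems for curves and for cubic threefolds~\cite{CG72}, the family is isotrivial, a contradiction. \qed

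\section{The Schottky Problem}
\label{S.schottky}

In this section ${g=5}$, and we prove Theorem~\ref{T.schottky}. Let ${\Ii\subset\Aa_5^-}$ be the set of pairs $(J(X),q_X)$. It is irreducible of dimension~$10$, and it lies in~$\Bb$ by Theorem~\ref{T.theta}. We have to show that an irreducible component~$Y$ of~$\Bb$ containing~$\Ii$ has dimension at most~$10$.

We expand the equations at a diagonal period matrix. This method goes back to Poincar\'e. It was applied to the Jacobian locus in~\cite{FGS21}, and to the vanishing of theta gradients in~\cite{GS09}.

\subsection{The Expansions}

We index the coordinates by $\Z/5\Z$. We map the Siegel space onto~$\Aa_5^-$ by taking for~$q$ the sum of the five odd characteristics of genus~$1$. Thus~$H$ is the orthogonal sum of five planes~$H_i$, and ${q=1}$ on each ${H_i\smallsetminus\{0\}}$. The \textsl{weight} of ${v=(v_i)}$ is the number of its non-zero components, and~$\Rr$ consists of the vectors of odd weight. The restriction of~$q_v$ to~$H_i$ is odd if and only if ${v_i=0}$.

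Let~$\omega$ be a primitive cube root of unity. On the blow-up of the Siegel space along the diagonal matrices we use the chart
$$
\tau_{ij}=\varepsilon y_{ij}\quad(i\neq j),\qquad y_{ij}=y_{ji},\qquad y_{02}=\omega .
$$
Its fifteen coordinates are~$\varepsilon$, the~$\tau_{ii}$ and the nine remaining~$y_{ij}$. Let~$p$ be a point of this chart with
$$
\varepsilon=0,\qquad y_{i,i+1}=1,\qquad y_{i,i+2}=\omega\qquad(i\in\Z/5\Z).
$$
Put ${P_0=y_{12}y_{34}+y_{13}y_{24}+y_{14}y_{23}}$, and define~$P_i$ by adding~$i$ to all the indices.

\begin{lemm}
\label{L.P}
The five polynomials~$P_i$ vanish at~$p$, and their differentials at~$p$ are linearly independent.
\end{lemm}

\begin{proof}
We have ${P_i(p)=1+\omega^2+\omega=0}$. The Jacobian matrix with respect to the five variables $y_{i,i+1}$ is circulant, with first row ${(0,1,\omega,1,0)}$. Its eigenvalues are ${\zeta^2(\zeta^{-1}+\omega+\zeta)}$, where ${\zeta^5=1}$. They do not vanish, since~$\omega$ is not real.
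\end{proof}

By the heat equation, the Taylor expansion of a theta function in the off-diagonal entries is obtained by applying the operator
$$
\exp\Bigl(\frac1{2\pi\sqrt{-1}}\sum_{i<j}\tau_{ij}\frac{\partial^2}{\partial z_i\,\partial z_j}\Bigr)
$$
to a product of five theta functions of genus~$1$. At the origin, the even functions of genus~$1$ do not vanish, and the odd one has a simple zero. Each odd factor must therefore be differentiated at least once. Writing~$\ast$ for a nowhere vanishing function of the~$\tau_{ii}$, we obtain
\begin{equation}
\label{E.expand}
\theta_v=
\begin{cases}
\ast+O(\varepsilon)&\text{if $v$ has weight $5$},\\
\ast\,\varepsilon y_{ij}+O(\varepsilon^2)&\text{if $v$ has weight $3$ and $v_i=v_j=0$},\\
\ast\,\varepsilon^2P_i+O(\varepsilon^3)&\text{if $v$ has weight $1$ and $v\in H_i$}.
\end{cases}
\end{equation}
In the same way, the odd theta function~$\vartheta$ with characteristic~$q$ satisfies
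\begin{equation}
\label{E.grad}
\frac{\partial\vartheta}{\partial z_i}(0,\tau)=\ast\,\varepsilon^2P_i+O(\varepsilon^3).
\end{equation}

\begin{lemm}
\label{L.limit}
The point~$p$ is a limit of points with ${\varepsilon\neq0}$ which map to~$\Ii$.
\end{lemm}

\begin{proof}
By~\eqref{E.grad} and Lemma~\ref{L.P}, the five equations ${\varepsilon^{-2}\,\partial\vartheta/\partial z_i(0,\tau)=0}$ define at~$p$ a smooth germ~$M$ of dimension~$10$, transversal to ${\{\varepsilon=0\}}$. At a point of~$M$ with ${\varepsilon\neq0}$, the odd function~$\vartheta$ has multiplicity at least~$3$ at the origin.

The abelian variety at such a point is indecomposable. Indeed, the decomposable period matrices form a locally finite union of translates of the block-diagonal loci. The decomposition of a principally polarized abelian variety is unique, so the only translates through a diagonal matrix are those obtained by grouping the coordinates. On each of them some~$\tau_{ij}$ vanishes, whereas ${y_{ij}\neq0}$ near~$p$.

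By a theorem of Casalaina-Martin~\cite{Ca08}, an indecomposable principally polarized abelian fivefold whose theta divisor has a point of multiplicity at least~$3$ lies in the closure of the locus of the~$J(X)$. This locus has the same dimension as~$M$, so a general point of~$M$ represents some~$J(X)$. The singular point of its theta divisor is unique, and hence ${q=q_X}$.
\end{proof}

\subsection{Proof of Theorem~\ref{T.schottky}}

Let~$Y'$ be the closure, in our chart, of the preimage of~$Y$. It is an analytic set of pure dimension $\dim Y$, and the function $\varepsilon\prod\theta_v$ vanishes identically on none of its components. By Lemma~\ref{L.limit}, it contains~$p$.

We claim that all the~$P_i$ vanish at every point~$p'$ of ${Y'\cap\{\varepsilon=0\}}$ close to~$p$. Choose a holomorphic arc in~$Y'$ through~$p'$ on which $\varepsilon\prod\theta_v$ is not identically zero, and put ${o(v)=\ord\theta_v/\ord\varepsilon}$ along this arc. By~\eqref{E.expand}, we have ${o(v)=0}$ in weight~$5$ and ${o(v)=1}$ in weight~$3$. Since all the~$\Psi_v$ are equal on the arc, the number
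$$
c=\sum_{w\in\Rr,\ \pair vw=0}o(w)-16\,o(v)
$$
does not depend on ${v\in\Rr}$.

Consider a set of three indices, exactly~$r$ of which lie in the support of~$v$. It is the support of ${\bigl(27+(-1)^r3^{3-r}\bigr)/2}$ vectors orthogonal to~$v$. So the number of vectors of weight~$3$ orthogonal to~$v$ is ${10\cdot13=130}$ when~$v$ has weight~$5$, and ${13+6\cdot15+3\cdot9=130}$ when~$v$ has weight~$3$. Among the non-zero vectors of~$H_i$, only~$v_i$ is orthogonal to~$v$ if ${v_i\ne0}$, and all three are if ${v_i=0}$.

For~$v$ of weight~$5$ this gives
$$
c=130+\sum_io(v_i).
$$
The components~$v_i$ can be chosen independently, so~$o$ takes a single value~$o_i$ on ${H_i\smallsetminus\{0\}}$. For~$v$ of weight~$3$ with ${v_i=v_j=0}$ we then get
$$
c=130+\sum_lo_l+2o_i+2o_j-16 .
$$
Hence ${o_i+o_j=8}$ for all ${i\neq j}$, that is, every~$o_i$ equals~$4$. If $P_i(p')$ were non-zero,~\eqref{E.expand} would give ${o_i=2}$. This proves the claim.

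By Lemma~\ref{L.P}, the equations ${\varepsilon=P_0=\dots=P_4=0}$ define a manifold of dimension~$9$ near~$p$. It contains the germ at~$p$ of ${Y'\cap\{\varepsilon=0\}}$, whose dimension is ${\dim Y-1}$. Therefore ${\dim Y\leqslant10}$, as required. \qed

{\footnotesize
\begin{thebibliography}{99}

\bibitem{AF02}
D.~Allcock, E.~Freitag, Cubic surfaces and Borcherds products, \textit{Comment. Math. Helv.} \textbf{77} (2002).

\bibitem{Be82}
A.~Beauville, Les singularit\'es du diviseur~$\Theta$ de la jacobienne interm\'ediaire de l'hypersurface cubique dans~$\Pp^4$, in \textit{Algebraic Threefolds}, Lecture Notes in Math. \textbf{947}, Springer, 1982.

\bibitem{Be86}
A.~Beauville, Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes, in \textit{Complex Analysis and Algebraic Geometry}, Lecture Notes in Math. \textbf{1194}, Springer, 1986.

\bibitem{CT99}
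J.~A.~Carlson, D.~Toledo, Discriminant complements and kernels of monodromy representations, \textit{Duke Math. J.} \textbf{97} (1999).

\bibitem{Ca08}
S.~Casalaina-Martin, Cubic threefolds and abelian varieties of dimension five.~II, \textit{Math. Z.} \textbf{260} (2008).

\bibitem{CF05}
S.~Casalaina-Martin, R.~Friedman, Cubic threefolds and abelian varieties of dimension five, \textit{J. Algebraic Geom.} \textbf{14} (2005).

\bibitem{CG72}
C.~H.~Clemens, P.~A.~Griffiths, The intermediate Jacobian of the cubic threefold, \textit{Ann. of Math.} \textbf{95} (1972).

\bibitem{CGL09}
E.~Colombo, B.~van Geemen, E.~Looijenga, Del Pezzo moduli via root systems, in \textit{Algebra, Arithmetic, and Geometry}, vol.~I, Progr. Math. \textbf{269}, Birkh\"auser, 2009.

\bibitem{FY07}
M.~Falk, S.~Yuzvinsky, Multinets, resonance varieties, and pencils of plane curves, \textit{Compos. Math.} \textbf{143} (2007).

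\bibitem{FGS21}
H.~M.~Farkas, S.~Grushevsky, R.~Salvati Manni, An explicit solution to the weak Schottky problem, \textit{Algebr. Geom.} \textbf{8} (2021).

\bibitem{GH12}
S.~Grushevsky, K.~Hulek, The class of the locus of intermediate Jacobians of cubic threefolds, \textit{Invent. Math.} \textbf{190} (2012).

\bibitem{GS09}
S.~Grushevsky, R.~Salvati Manni, The loci of abelian varieties with points of high multiplicity on the theta divisor, \textit{Geom. Dedicata} \textbf{139} (2009).

\bibitem{Ig72}
J.-I.~Igusa, \textit{Theta Functions}, Grundlehren Math. Wiss. \textbf{194}, Springer, 1972.

\bibitem{Iv06}
N.~V.~Ivanov, Fifteen problems about the mapping class groups, in \textit{Problems on Mapping Class Groups and Related Topics}, Proc. Sympos. Pure Math. \textbf{74}, AMS, 2006.

\bibitem{KL81}
D.~S.~Kubert, S.~Lang, \textit{Modular Units}, Grundlehren Math. Wiss. \textbf{244}, Springer, 1981.

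\bibitem{Lo09}
M.~L\"onne, Fundamental groups of projective discriminant complements, \textit{Duke Math. J.} \textbf{150} (2009).

\bibitem{Na82}
I.~Naruki, Cross ratio variety as a moduli space of cubic surfaces, \textit{Proc. London Math. Soc.} \textbf{45} (1982).

\bibitem{Ra72}
C.~P.~Ramanujam, Remarks on the Kodaira vanishing theorem, \textit{J. Indian Math. Soc.} \textbf{36} (1972).

\bibitem{Sa24}
N.~Salter, Topological monodromy kernels for fundamental groups of discriminant complements, arXiv:2410.05195.

\bibitem{Sc73}
W.~Schmid, Variation of Hodge structure: the singularities of the period mapping, \textit{Invent. Math.} \textbf{22} (1973).

\bibitem{Sc88}
F.~Schottky, Zur Theorie der Abelschen Functionen von vier Variabeln, \textit{J. reine angew. Math.} \textbf{102} (1888).

\bibitem{To00}
B.~Totaro, The topology of smooth divisors and the arithmetic of abelian varieties, \textit{Michigan Math. J.} \textbf{48} (2000).

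\bibitem{Zu79}
S.~Zucker, Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e metric, \textit{Ann. of Math.} \textbf{109} (1979).

\end{thebibliography}
}

\end{document}
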